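```latex
\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{{\bf R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Weyl's law and total curvature]{A universal remainder estimate in Weyl's law
for submanifolds of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Laplacian on functions or forms on a closed submanifold of $\R^m$ of dimension $n\ge 3$
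with second fundamental form $A$. We prove that, at every frequency $\lambda$, the remainder in Weyl's law
is bounded by $C(\lambda^{n-1}\int|A|+\int|A|^n)$, where $C$ depends only on $m$. The order in $\lambda$ is
sharp, and no pointwise bound on the curvature or on the injectivity radius is involved. A slightly weaker
estimate is obtained for surfaces.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $M$ be a smooth compact Riemannian manifold without boundary, not necessarily connected, of dimension
$n\ge 2$, and let $X=(X_1,\dots,X_m):M\to\R^m$ be a smooth isometric immersion with second fundamental
form $A$. Let $P=dd^*+d^*d$ be the Hodge Laplacian. We fix a degree $0\le k\le n$ and denote by
$N(\lambda)$ the number of eigenvalues of $P$ on $k$-forms that do not exceed $\lambda^2$. For $k=0$ this
is the counting function of the Laplace--Beltrami operator. Weyl's law (see \cite{Ga} for forms) says that
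\begin{equation}\label{eq:1.1}
\lim_{\lambda\to\infty}\lambda^{-n}N(\lambda)=c_{n,k}\vol(M),\qquad
c_{n,k}=\binom nk\frac{\omega_n}{(2\pi)^n},
\end{equation}
where $\omega_n$ is the volume of the unit ball of $\R^n$. For a fixed manifold the remainder is
$\cO(\lambda^{n-1})$, by the work of Levitan \cite{Le}, Avakumovi\'c \cite{Av} and H\"ormander \cite{Ho}
(see \cite{Iv1} for systems). The constant produced by these proofs depends on the injectivity radius and on
many derivatives of the metric. We ask which geometric quantities actually control it, and from which
frequency on the Weyl term is a good approximation. The answer is that two integrals of the curvature suffice.

\begin{Theorem}\label{th:1}
Let $n\ge3$. There is a constant $C$, depending only on $m$, such that for all $\lambda>0$
\begin{equation}\label{eq:1.2}
\left|N(\lambda)-c_{n,k}\vol(M)\lambda^n\right|\le C\left(\lambda^{n-1}\int_M|A|+\int_M|A|^n\right).
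\end{equation}
\end{Theorem}

The inequality is invariant under dilations. For large $\lambda$ it gives the sharp remainder, with the total
curvature $\int|A|$ as constant. As $\lambda\to0$ it bounds the Betti numbers by $C\int|A|^n$, which is a
well-known consequence of the Chern--Lashof theorem \cite{CL}.

The earlier results closest to (\ref{eq:1.2}) are of two kinds. Those of the first kind keep the order
$\lambda^{n-1}$ and lower the regularity. Zielinski \cite{Zi}, Ivrii \cite{Iv2} and Bronstein--Ivrii
\cite{BI} reached coefficients whose first derivatives have a H\"older or logarithmic modulus of continuity
(see also \cite{Mi}). This covers submanifolds of class $C^{2,\alpha}$, as used in \cite{GKLP}, with
constants depending on the corresponding norms in an atlas. The results of the second kind are uniform in the
geometry, but do not give a remainder of sharp order. The heat kernel comparison of Cheng--Li--Yau \cite{CLY}
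for minimal submanifolds and the universal inequalities of El Soufi--Harrell--Ilias \cite{EHI} are one-sided
bounds. The quantitative Weyl law of Chitour--Prandi--Rizzi \cite{CPR} is derived from the heat trace, under
pointwise bounds on the curvature and on the injectivity radius. We know of no earlier estimate of sharp
order in terms of curvature integrals alone.

Theorem \ref{th:1} is the case $p=n$ of the next statement, which also applies to surfaces.

\begin{Theorem}\label{th:2}
Let $p\ge n\ge 2$ and $p>2$. There is a constant $C$, depending only on $m$ and $p$, such that for all
$\lambda>0$
\begin{equation}\label{eq:1.3}
\left|N(\lambda)-c_{n,k}\vol(M)\lambda^n\right|\le
C\left(\lambda^{n-1}\int_M|A|+\lambda^{n-p}\int_M|A|^p\right).
\end{equation}
\end{Theorem}

Our proof does not cover the endpoint $n=p=2$, and we do not know whether $C$ can be taken independent of the
codimension.

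We use neither local coordinates nor a parametrix. After a dilation we may take $\lambda\sim1$. The
derivatives along the tangential parts of the constant vector fields of $\R^m$ then commute with $P$, and
with one another, up to errors whose trace norm at bounded energy is controlled by the right-hand side of
(\ref{eq:1.3}) (Sections 3 and 4). With these derivatives we build absorbing terms which leave only the waves
travelling in one direction of $\R^m$. The resulting operators are inverted by an a priori estimate
(Section 5). In Section 6 we show that $\pi N(\lambda)$ is, up to an admissible error, an alternating sum of
the arguments of their determinants. In Section 7 a trace identity shows that this sum is almost homogeneous
of degree $n$ in $\lambda$. The coefficient is then read off from (\ref{eq:1.1}).

Several ingredients come from elsewhere. The idea of following a wave in one direction only goes back, in
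this subject, to Seeley \cite{Se}. The a priori estimate is a positive commutator argument in the manner of
Mourre \cite{Mo}; see \cite{JMP} for one-sided bounds and \cite{Ro} for dissipative operators. The rotation
used in Lemma \ref{lem:rot} is the usual cut-and-paste device of index theory (see e.g. \cite{Bu}). The trace
identity is a non-self-adjoint form of the sum rules of Harrell--Stubbe \cite{HS}, which were applied to
submanifolds in \cite{EHI}. For Schatten classes and determinants we refer to \cite{Si}.

\section{Applications to the distribution of the eigenvalues}

In this section $n\ge3$, and $\lambda_1^2\le\lambda_2^2\le\cdots$, $\lambda_j\ge0$, are the eigenvalues of $P$
on $k$-forms. Theorem \ref{th:1} locates each of them, with an error independent of the index.

\begin{corol}
There is a constant $C=C(m)$ such that for all $j\ge1$
$$\left|\left(c_{n,k}\vol(M)\right)^{1/n}\lambda_j-j^{1/n}\right|\le C\|A\|_{L^n(M)}.$$
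\end{corol}

{\it Proof.} Put $x=(c_{n,k}\vol(M))^{1/n}\lambda$ and $y=\|A\|_{L^n}$. By (\ref{eq:1.2}) and H\"older's
inequality, $|N(\lambda)-x^n|\le C(x^{n-1}y+y^n)$. Treating $x\le y$ and $x>y$ separately, we get
$|N(\lambda)^{1/n}-x|\le Cy$. It remains to use that $N(\lambda)\ge j$ for $\lambda>\lambda_j$ and
$N(\lambda)<j$ for $\lambda<\lambda_j$.
\eproof

Thus Weyl's law sets in, uniformly over all submanifolds, as soon as $j\gg\int|A|^n$. Subtracting
(\ref{eq:1.2}) at two frequencies, we also obtain bounds on the multiplicities and on the gaps.

\begin{corol}
Set $t_\lambda=\vol(M)^{-1}\int_M\left(|A|+\lambda^{1-n}|A|^n\right)$. There is a constant $C=C(m)$ such that
the multiplicity of any eigenvalue $\lambda^2>0$ is at most $C\vol(M)\lambda^{n-1}t_\lambda$, and
$$C^{-1}\vol(M)\lambda^{n-1}t\le N(\lambda+t)-N(\lambda)\le C\vol(M)\lambda^{n-1}t
\quad\mbox{for}\quad Ct_\lambda\le t\le\lambda.$$
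\end{corol}

\noindent
{\bf Remark.} The power $\lambda^{n-1}$ in (\ref{eq:1.2}) cannot be lowered, since the multiplicities on the
round sphere are of this order. Moreover, (\ref{eq:1.3}) is false for every $p<n$. Indeed, take $k=0$, fix
$\lambda$, and let $M$ be a sphere whose radius tends to zero. Then $N(\lambda)\ge1$, while all the other
terms tend to zero.

\section{Estimates in Schatten classes}

From now on $p$ is as in Theorem \ref{th:2}, and
$$b=\int_M\left(|A|+|A|^p\right),\qquad w=\left(|A|+|A|^2\right)^{1/2}.$$
All constants, including those implied by $\lesssim$ and $\cO$, are independent of $M$ and $X$. They may
depend on $m$ and $p$, on the number of derivatives taken, and on auxiliary functions of one real variable.
Note that
\begin{equation}\label{eq:3.1}
\|w\|_{L^q}\lesssim b^{1/q},\qquad 2\le q\le p.
\end{equation}

Our operators act on the space of complex $L^2$ forms of all degrees, and $\|\cdot\|_q$ is the Schatten norm.
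For $1\le a\le m$ put $\partial_aY=i[Y,X_a]$. These derivations commute with each other and with taking
adjoints, and they vanish on bundle maps. We use three classes of operators.
\begin{itemize}
\item $Y\in\cA$ if $\|\partial^\alpha Y\|\le C_\alpha$ for all multi-indices $\alpha$.
\item $Y\in\cL_q$, $1\le q\le\infty$, if every $\partial^\alpha Y$ can be written as $Y'+Y''$, with
$\|Y'\|_q\le C_\alpha b^{1/q}$ and ${\rm rank}\,Y''\le C_\alpha b$. No bound on $\|Y''\|$ is required.
\item $\cJ_q=\cA\cap\cL_q$.
\end{itemize}
Membership in a class is thus a statement about uniformity in $M$ and $X$, and in any other parameter on
which the operator depends. Splitting off the singular values larger than $1$, we see that
$\cL_q\subset\cL_r$ for $q\le r$. By the Leibniz rule and H\"older's inequality,
\begin{equation}\label{eq:3.2}
\cL_q\cL_r\subset\cL_s\qquad\mbox{if}\quad s\ge1,\quad 1/s\le1/q+1/r.
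\end{equation}
For $Y\in\cJ_q$ we have $\|\partial^\alpha Y\|_q\lesssim b^{1/q}$, because the first $\cO(b)$ singular values
are $\cO(1)$.

\begin{lemma}\label{lem:fc}
Let $Y=Y^*\in\cA$ and $F\in C^\infty(\R)$. Then $F(Y)\in\cA$. If $Z\in\cA$ and $[Y,Z]\in\cJ_q$, then
$[F(Y),Z]\in\cJ_q$.
\end{lemma}

{\it Proof.} We may assume that $F$ has compact support. Then $F(Y)=\int\widehat F(t)e^{itY}dt$ with
$\widehat F$ rapidly decreasing. We have
\begin{equation}\label{eq:3.3}
[e^{itY},Z]=i\int_0^te^{isY}[Y,Z]e^{i(t-s)Y}ds.
\end{equation}
Repeated use of this formula with $Z=X_a$ gives
$\|\partial^\alpha e^{itY}\|\lesssim\langle t\rangle^{|\alpha|}$, where $\langle t\rangle=1+|t|$. Both
assertions follow.
\eproof

Let $\tau$ be either the function $\lfloor X\rfloor:M\to{\bf Z}^m$ (integer parts of the coordinates), or
$\lfloor\omega\cdot X\rfloor:M\to{\bf Z}$ with $\omega\in\{\pm1\}^m$. We write
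$Y_{jl}=1_{\{\tau=j\}}Y1_{\{\tau=l\}}$.

\begin{lemma}\label{lem:blocks}
For $Y\in\cA$, $K\in\cJ_1$ and every $r\ge0$,
\begin{equation}\label{eq:3.4}
\|Y_{jl}\|\le C_r\langle j-l\rangle^{-r},\qquad \sum_j\|K_{j,j+l}\|_1\le C_r\,b\,\langle l\rangle^{-r}.
\end{equation}
Moreover, there is $\kappa\in\cJ_1$, $\kappa\ge0$, such that
\begin{equation}\label{eq:3.5}
|\langle Ku,u'\rangle|\le\|\kappa^{1/2}u\|\,\|\kappa^{1/2}u'\|\quad\mbox{for all }u,u'.
\end{equation}
\end{lemma}

{\it Proof.} The function $\tau$ differs from $X$, or from $\omega\cdot X$, by a bounded function. Hence the
iterated commutators with $\tau$ satisfy the same bounds as those with $X$. The operators $\sum_jY_{j,j+l}$
are the Fourier coefficients of $\xi\mapsto e^{-i\xi\cdot\tau}Ye^{i\xi\cdot\tau}$, so they decay rapidly in
$l$. The same holds for $K$ in trace norm, and $\|\sum_jK_{j,j+l}\|_1=\sum_j\|K_{j,j+l}\|_1$. This proves
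(\ref{eq:3.4}).

Now take $\tau=\lfloor X\rfloor$ and $\kappa=\sum_{j,l}(|K_{jl}|+|(K_{jl})^*|)$. The polar decomposition and
the Cauchy--Schwarz inequality give (\ref{eq:3.5}). By (\ref{eq:3.4}), $\|\kappa\|\lesssim1$ and
$\|\kappa\|_1\lesssim b$. Since $\kappa$ commutes with $\tau$, we may compute $\partial^\alpha\kappa$ with $X$
replaced by the bounded function $X-\tau$. Thus $\kappa\in\cJ_1$.
\eproof

Put $G=(1+P)^{-1}$. The commutators of $d$ and $d^*$ with $X_a$ are bundle maps of norm at most $1$, and
$\|du\|^2+\|d^*u\|^2=\|(d+d^*)u\|^2$. Therefore the operators $(d+d^*\pm i)^{-1}$ belong to $\cA$, and so do
their products with $d$ or $d^*$ on either side. As $G$ commutes with $d$ and $d^*$, it follows that
\begin{equation}\label{eq:3.6}
G,\ dG,\ d^*G,\ dd^*G,\ d^*dG\in\cA.
\end{equation}
If $f\in C_0^\infty(\R)$, then $f(P)$ is a smooth function of $G$, so $f(P)\in\cA$. The main estimate of this
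section is

\begin{prop}\label{prop:sch}
For every $f\in C_0^\infty(\R)$ we have $wf(P)\in\cL_2$.
\end{prop}

{\it Proof.} Let $L=\nabla^*\nabla+|A|^2+1$ and $R=L^{-1}$. By the Weitzenb\"ock formula and the Gauss
equation, $1+P=L+w\gamma w$, where $\gamma$ is a bundle map with $|\gamma|\lesssim1$. Put $q_j=\max(2,p/j)$.
We use the following properties of $R$, whose proof we postpone.

\begin{lemma}\label{lem:R}
{\rm (i)} $wR^j\in\cL_{q_j}$ for every integer $j\ge1$.

{\rm (ii)} For every $\epsilon>0$, the operator $wR^{1/2}$ has at most $C_\epsilon b$ singular values larger
than $\epsilon$.
\end{lemma}

The operator $\partial_aL$ satisfies
$|\langle(\partial_aL)u,u'\rangle|\le\|\nabla u\|\|u'\|+\|u\|\|\nabla u'\|$, and
$\partial_a\partial_cL=2\nabla X_a\cdot\nabla X_c$ is a bounded function. Hence
$\partial^\alpha R=R^{1/2}Y_\alpha R^{1/2}$ with $\|Y_\alpha\|\lesssim1$. By (ii), the operator $B=wRw\gamma$
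belongs to $\cL_\infty$, and $B=B'+B''$ with $\|B'\|\le1/2$ and ${\rm rank}\,B''\lesssim b$. We claim that
\begin{equation}\label{eq:3.7}
(1+B)Y\in\cL_q\quad\Longrightarrow\quad Y\in\cL_q.
\end{equation}
Indeed, $Y=(1+B')^{-1}((1+B)Y-B''Y)$ is a decomposition of the required kind. The same argument applies to
$\partial^\alpha Y$ by induction on $|\alpha|$, since $(1+B)\partial^\alpha Y$ differs from
$\partial^\alpha((1+B)Y)$ by terms $\partial^\beta B\,\partial^{\alpha-\beta}Y$ with $\beta\ne0$.

The resolvent identity gives $G^j=R^j-\sum_{l=1}^jR^lw\gamma wG^{j+1-l}$. Multiplying by $w$ and moving the
term $l=1$ to the left, we get
$$(1+B)wG^j=wR^j-\sum_{l=2}^j(wR^{l-1})(Rw)\gamma(wG^{j+1-l}).$$
Here $Rw\in\cL_\infty$ and $1/q_{l-1}+1/q_{j+1-l}\ge1/q_j$. So (i), (\ref{eq:3.2}) and (\ref{eq:3.7}) show, by
induction on $j$, that $wG^j\in\cL_{q_j}$. To conclude, take $j\ge p/2$ and write
$wf(P)=wG^j\cdot(1+P)^jf(P)$.
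\eproof

{\it Proof of Lemma \ref{lem:R}.} The mean curvature vector $H=\Delta X$ satisfies $|H|\le\sqrt n|A|$. The
Michael--Simon inequality (\cite{MS}; see also \cite{HSp}) states that
$\|u\|_{L^{n/(n-1)}}\le C_n\int(|\nabla u|+|H||u|)$ for functions $u$ on $M$. Since $p\ge n$, it implies
$\|u\|_{L^{p/(p-1)}}\lesssim\int(|\nabla u|+(1+|A|)|u|)$. Applying this to $|u|^{2(p-1)/(p-2)}$ we obtain
$$\|u\|^2_{L^{2p/(p-2)}}\lesssim\langle L_0u,u\rangle,\qquad L_0=-\Delta+|A|^2+1.$$
By Varopoulos' theorem \cite[Theorem 2.4.2]{Da}, this Sobolev inequality implies that the heat kernel of $L_0$
satisfies $0\le k_t(x,y)\lesssim t^{-p/2}$ for all $t>0$. By Kato's inequality \cite{HSU}, the kernel of
$e^{-tL}$ is bounded in norm by $k_t$.

For $\zeta\in\R^m$ we have
$$\Delta e^{\zeta\cdot X}\le(|\zeta|^2+\zeta\cdot H)e^{\zeta\cdot X}
\le\left((1+n/4)|\zeta|^2+|A|^2\right)e^{\zeta\cdot X}.$$
Thus $L_0e^{\zeta\cdot X}\ge\frac12e^{\zeta\cdot X}$ when $|\zeta|^2\le(2+n/2)^{-1}$, and the maximum principle
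gives $e^{-tL_0}e^{\zeta\cdot X}\le e^{-t/2}e^{\zeta\cdot X}$. Consequently, for every $r$,
$$\int_Mk_t(x,y)\langle X(x)-X(y)\rangle^r\,dy\le C_re^{-t/2}.$$
The kernel of $\partial^\alpha e^{-tL}$ is that of $e^{-tL}$ multiplied by $i^{|\alpha|}(X(y)-X(x))^\alpha$.
Hence, for any function $V$ on $M$,
$$\|V\partial^\alpha e^{-tL}\|_q\lesssim t^{-p/(2q)}e^{-t/4}\|V\|_{L^q},\qquad 2\le q\le\infty.$$
This follows from Schur's test for $q=\infty$, from the two bounds on $k_t$ for $q=2$, and by interpolation in
between. We take $V=w$ and $q=q_j$, multiply by $t^{j-1}$ and integrate in $t$. Since $p/(2q_j)\le j/2$,
assertion (i) follows from (\ref{eq:3.1}).

Assertion (ii) is a Cwikel--Lieb--Rozenblum bound, and we recall Rumin's argument \cite{Ru}, \cite{Fr}. Let
$y_1,\dots,y_J$ be orthonormal, and suppose that the forms $u_j=R^{1/2}y_j$ satisfy $\|wu_j\|>\epsilon$. Put
$\rho=\sum|u_j|^2$. By the heat kernel bound, the kernel of $1_{\{L\le\mu\}}$ is $\cO(\mu^{p/2})$ on the
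diagonal. Since $p>2$, that of $R1_{\{L\le\mu\}}$ is $\cO(\mu^{p/2-1})$. Bessel's inequality then gives
$\sum_j|1_{\{L\le\mu\}}u_j|^2\lesssim\mu^{p/2-1}$ pointwise. Hence
\begin{align*}
J=\sum_j\langle Lu_j,u_j\rangle&=\int_M\int_0^\infty\sum_j|1_{\{L>\mu\}}u_j|^2\,d\mu\\
&\ge\int_M\int_0^\infty\left(\rho^{1/2}-C\mu^{(p-2)/4}\right)_+^2d\mu\gtrsim\int_M\rho^{p/(p-2)}.
\end{align*}
Therefore $\epsilon^2J\le\int w^2\rho\lesssim\|w\|_{L^p}^2J^{1-2/p}$, that is, $J\lesssim\epsilon^{-p}b$.
\eproof

\section{Calculus of the tangential derivatives}

In this section $f$ and $g$ are real functions in $C_0^\infty(\R)$, and we abbreviate $f(P)$ to $f$. Some of
our errors are small in trace norm only after the energy has been cut off on both sides. We therefore set
$$\cB=\{Y\in\cL_\infty:\ [f,Y]\in\cL_2\ \mbox{for all }f\},\qquad
\cK=\{Y\in\cL_2:\ fYf\in\cL_1\ \mbox{for all }f\}.$$
Both classes are stable under adjoints, $\cB$ is an algebra, and $\cK$ is a two-sided ideal of $\cB$. Indeed,
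if $B\in\cB$, $Y\in\cK$ and $g=1$ on ${\rm supp}\,f$, then
$$fBYf=fBg\,(gYg)f+f[g^2,B]\,Yf\in\cL_1+\cL_2\cL_2\subset\cL_1.$$
We write $Y\equiv Y'$ when $Y-Y'\in\cK$.

Let $Z_a=\nabla X_a$ be the tangential part of the $a$-th coordinate vector of $\R^m$. Then
$|\nabla Z_a|\le|A|$, and $\sum_aZ_a\otimes Z_a$ is the identity of $TM$. Define
$$\pi_a=-i\Lie_{Z_a}=-i(d\iota_{Z_a}+\iota_{Z_a}d).$$
We denote by $\cO(A^j)$ any bundle map bounded pointwise by $C|A|^j$. With this notation,
\begin{equation}\label{eq:4.1}
\pi_a=-i\nabla_{Z_a}+\cO(A),\qquad\pi_a^*=\pi_a+\cO(A),\qquad\partial_aP=2\pi_a+\cO(A),
\end{equation}
\begin{equation}\label{eq:4.2}
\sum_a\partial_a\pi_a=\sum_a|Z_a|^2=n,\qquad
\sum_a\nabla_{Z_a}^*\nabla_{Z_a}=\nabla^*\nabla=P+\cO(A^2).
\end{equation}
By (\ref{eq:3.6}), the operators $G\pi_af$ and $g\pi_af$ belong to $\cA$. The next proposition says that,
modulo $\cK$, the $\pi_a$ obey the same rules as the momentum operators of a flat space.

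\begin{prop}\label{prop:calc}
The operators $\pi_af$ belong to $\cB$. Modulo $\cK$, they are self-adjoint and they commute with one another
and with every $g$. Furthermore,
\begin{gather}
\sum_a(\pi_af)(\pi_ag)\equiv Pfg,\label{eq:4.3}\\
\partial_af\equiv2\pi_af',\label{eq:4.4}\\
\sum_a\partial_a(f\pi_af)\equiv nf^2+4Pff'.\label{eq:4.5}
\end{gather}
\end{prop}

{\it Proof.} We have $|A|\le w$ and $|A|+|A|^2=w^2$. So Proposition \ref{prop:sch} gives
\begin{equation}\label{eq:4.6}
B\,\cO(A)fB'\in\cK,\qquad f\,\cO(A^2)g\in\cL_1\subset\cK,
\end{equation}
whenever $B,B'\in\cA$ commute with $G$.

The Lie derivative commutes with $d$. Hence its adjoint, which has the form $-\Lie_{Z_a}+e_a$ with
$e_a=\cO(A)$, commutes with $d^*$. It follows that $[d^*,\Lie_{Z_a}]=[d^*,e_a]$, and we get the Rellich type
identity
$$[P,\Lie_{Z_a}]=dd^*e_a-de_ad^*+d^*e_ad-e_ad^*d.$$
Together with (\ref{eq:3.6}) and (\ref{eq:4.6}), it implies
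\begin{equation}\label{eq:4.7}
[G,\pi_a]f=-G[P,\pi_a]Gf\in\cK.
\end{equation}
Let $Y=G\pi_a(1+P)f\in\cA$. By (\ref{eq:4.7}), $Y\equiv\pi_af$ and $[G,Y]\in\cK\cap\cA$. We apply Lemma
\ref{lem:fc} to $Y$ with $q=2$, and to $g_1Yg_1$, $g_1\in C_0^\infty(\R)$, with $q=1$. This gives
$[g,Y]\in\cK$. Thus $\pi_af\in\cB$ and $g\pi_af\equiv\pi_afg$. Choosing $g=1$ on ${\rm supp}\,f$, we obtain
$$(\pi_af)^*\equiv(g\pi_af)^*\equiv f\pi_ag\equiv\pi_af.$$

Next, by (\ref{eq:4.1}) and (\ref{eq:4.6}),
$(\pi_af)(\pi_cg)\equiv f\pi_a^*\pi_cg\equiv f\pi_a\pi_cg$. The operator $-[\pi_a,\pi_c]$ is the Lie
derivative along $[Z_a,Z_c]$, a vector field of length at most $2|A|$. Cartan's formula and (\ref{eq:4.6})
give $f[\pi_a,\pi_c]g\in\cK$. In particular $\pi_af$ and $\pi_cf$ commute modulo $\cK$. The same then holds
for $\pi_af$ and $\pi_cg$: write $\pi_af=(\pi_af_1)f$ and $\pi_cg=(\pi_cf_1)g$, with $f_1=1$ on both supports.
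Similarly, $(\pi_af)(\pi_ag)\equiv(\nabla_{Z_a}f)^*(\nabla_{Z_a}g)$, so (\ref{eq:4.3}) follows from
(\ref{eq:4.2}) and (\ref{eq:4.6}).

To prove (\ref{eq:4.4}), consider $Y=(\partial_aG)g=-G(\partial_aP)Gg\in\cA$. By (\ref{eq:4.1}) and
(\ref{eq:4.7}), $Y\equiv-2\pi_aG^2g$ and $[G,Y]\in\cK\cap\cA$. Write $f=F(G)$ with $F\in C_0^\infty(\R)$, so
that $f'=-G^2F'(G)$. By (\ref{eq:3.3}),
$$(\partial_af)g-YF'(G)=i\int\widehat F(t)\int_0^t[e^{isG},Y]e^{i(t-s)G}\,ds\,dt.$$
A second use of (\ref{eq:3.3}) shows that the right-hand side lies in $\cK$. Hence
$(\partial_af)g\equiv2\pi_af'g$ for all $f$ and $g$. If $g=1$ near ${\rm supp}\,f$, we conclude that
$$\partial_af=(\partial_af)g+((\partial_ag)f)^*\equiv2\pi_af'.$$
Finally, by (\ref{eq:4.2}) the left-hand side of (\ref{eq:4.5}) equals
$nf^2+\sum_a\left((\partial_af)(\pi_af)+(f\pi_a)(\partial_af)\right)$. Since $f\pi_a\equiv(\pi_af)^*$, the
relation (\ref{eq:4.5}) follows from (\ref{eq:4.3}) and (\ref{eq:4.4}).
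\eproof

\section{A priori estimates for directed operators}

Let $\omega\in\{\pm1\}^m$ and $\tau=\lfloor\omega\cdot X\rfloor$. Consider an operator $D=S-i\Gamma$, where
$S,\Gamma\in\cA$ are self-adjoint, $\Gamma\ge0$, and $D-z$ is compact for some number $z\ne0$. We call $D$
{\it $\omega$-directed} if there are constants $c_0,C>0$ such that
\begin{equation}\label{eq:5.1}
c_0\|u\|^2\le\langle i[S,\tau]u,u\rangle+C\|Du\|^2\quad\mbox{for all }u.
\end{equation}
Let $\cA_\omega$ be the class of operators whose blocks with respect to $\tau$ satisfy
$$\|Y_{jl}\|\le C_r\langle j-l\rangle^{r_0}\langle(l-j)_+\rangle^{-r}$$
for some fixed $r_0$ and all $r$. It contains $\cA$. It is an algebra, because the sequences which decrease
rapidly at $-\infty$ and grow at most polynomially at $+\infty$ are stable under convolution. By
(\ref{eq:3.4}) and the cyclicity of the trace,
\begin{equation}\label{eq:5.2}
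|\tr(YKY')|\lesssim b\qquad\mbox{for}\quad K\in\cJ_1,\quad Y,Y'\in\cA_\omega.
\end{equation}

\begin{prop}\label{prop:dir}
If $D$ is $\omega$-directed, then it is invertible and $D^{-1}\in\cA_\omega$.
\end{prop}

{\it Proof.} Fix $j_0,l_0\in{\bf Z}$ and $r\ge1$. Let $Du=y$, with $y$ supported in $\{\tau=l_0\}$. Put
$\beta(s)=\langle s\rangle^{2r}$ for $s\le0$ and $\beta(s)=\langle s\rangle^{-2}$ for $s\ge0$. For a large
integer $\Lambda$, to be chosen depending on $r$, define positive weights by
$$h_j^2=\frac1\Lambda\left(\beta\Big(\frac{j-l_0}\Lambda\Big)
+\Big\langle\frac{j-j_0}\Lambda\Big\rangle^{-2}\right),\qquad g_j=\sum_{l\ge j}h_l^2.$$
We have $h_j/h_l\le\langle(j-l)/\Lambda\rangle^{r+1}$, and therefore $g_j\gtrsim\Lambda h_j^2$. It follows
that, for some $r_1$ depending only on $r$,
\begin{align*}
|h_j/h_l-1|&\lesssim\Lambda^{-1}\langle j-l\rangle^{r_1},\\
|g_l-g_j+(l-j)h_jh_l|+\big(g_j^{1/2}-g_l^{1/2}\big)^2&\lesssim\Lambda^{-1}\langle j-l\rangle^{r_1}h_jh_l,
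\end{align*}
uniformly in $j_0$, $l_0$ and $\Lambda$. Let $h$ and $g$ be the operators of multiplication by $h_\tau$ and
$g_\tau$. By (\ref{eq:3.4}) and Schur's test, these inequalities yield
\begin{align*}
\|Dhu\|&\le\|hy\|+\cO(\Lambda^{-1})\|hu\|,\\
\langle i[S,\tau]hu,hu\rangle&=-\langle i[S,g]u,u\rangle+\cO(\Lambda^{-1})\|hu\|^2,\\
\re\langle\Gamma u,gu\rangle&=\langle\Gamma g^{1/2}u,g^{1/2}u\rangle+\cO(\Lambda^{-1})\|hu\|^2.
\end{align*}
On the other hand, the equation $Du=y$ gives
$$-\langle i[S,g]u,u\rangle=-2\im\langle y,gu\rangle-2\re\langle\Gamma u,gu\rangle.$$
We apply (\ref{eq:5.1}) to $hu$, use that $\Gamma\ge0$, and fix $\Lambda$ so large that the terms
$\cO(\Lambda^{-1})$ can be absorbed. Since $g_{l_0}\lesssim1$ and $1\le\Lambda h_{l_0}^2\le2$, we get
$$\|hu\|^2\lesssim|\langle y,gu\rangle|+\|hy\|^2\lesssim\|y\|\|hu\|+\|y\|^2.$$
Hence $\|hu\|\lesssim\|y\|$. Taking $y=0$ we see that $D$ is injective, and so it is invertible by the Fredholm
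alternative. Moreover,
$\|(D^{-1})_{j_0l_0}\|\lesssim h_{j_0}^{-1}\lesssim\langle(l_0-j_0)_+\rangle^{-r}$.
\eproof

\section{Reduction to directed operators}

All the operators below preserve the degree, and from now on we restrict them to $k$-forms. Fix a
non-decreasing function $\varphi\in C^\infty(\R)$ with $\varphi(s)=s$ for $s\le5$ and $\varphi(s)=6$ for
$s\ge7$. For $1\le E\le4$ put
$$S=\varphi(P)-E,\qquad z=6-E.$$
If $E$ is not an eigenvalue of $P$, then $S$ is invertible and has exactly $N(\sqrt E)$ negative eigenvalues.
On the spectrum of $P$, the function $\varphi-6$ agrees with a function in $C_0^\infty(\R)$, so Section 4
applies to it.

Take a real function $\chi\in C_0^\infty((-1,8))$ equal to $1$ on $[0,7]$, and set
$$v_a=\tfrac12\chi(P)(\pi_a+\pi_a^*)\chi(P)\in\cA.$$
These operators are self-adjoint, and $v_a\equiv\pi_a\chi^2(P)$. By Proposition \ref{prop:calc},
\begin{equation}\label{eq:6.1}
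K_0:=\sum_av_a^2-P\chi^4(P)\in\cJ_2,\qquad K_a:=\partial_aS-2v_a\varphi'(P)\in\cJ_2.
\end{equation}
The commutators $[v_a,v_c]$ and $[v_a,\varphi(P)]$ lie in $\cK\cap\cA$, and they do not change when multiplied
on both sides by a suitable cut-off $f(P)$. Hence they lie in $\cJ_1$. By Lemma \ref{lem:fc}, the operator
$\varphi(P)$ and all smooth functions of the individual $v_a$ commute with one another modulo $\cJ_1$.

Let $C_0\ge1$ be a constant bounding all the norms $\|v_a\|$, and let $\delta=(16mC_0)^{-1}$. Choose a real
function $\theta\in C^\infty(\R)$ with $\theta(t)=0$ for $t\le\delta$ and $\theta(t)=1$ for $t\ge2\delta$. The
absorbing terms are
$$\Gamma_a^\pm=\theta(\pm v_a)^2,\qquad\Gamma_a^0=\Gamma_a^++\Gamma_a^-.$$
For a word $\varepsilon\in\{+,-,0\}^l$, $0\le l\le m$, we put
$$\Gamma_\varepsilon=\sum_{a\le l}\Gamma_a^{\varepsilon_a},\qquad
T_\varepsilon=\varphi(P)-i\Gamma_\varepsilon,\qquad
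{\rm sgn}\,\varepsilon=(-1)^{\#\{a:\,\varepsilon_a=0\}}.$$
The words of length $m$ will be called complete.

\begin{lemma}\label{lem:rot}
There are direct sums $T^+$ and $T^-$ of $\cO(1)$ operators $T_\varepsilon$, $\varepsilon$ complete, and a
unitary operator $U$, such that
\begin{equation}\label{eq:6.2}
U(\varphi(P)\oplus T^-)U^*=T^++K,
\end{equation}
where $K$ is a matrix with entries in $\cJ_1$. The number of occurrences of a complete word $\varepsilon$ in
$T^+$, minus the number of its occurrences in $T^-$, equals ${\rm sgn}\,\varepsilon$.
\end{lemma}

{\it Proof.} Write $Y\sim Y'$ if $UYU^*-Y'$ has entries in $\cJ_1$ for some unitary matrix $U$ with entries in
$\cA$. This is an equivalence relation, and it is compatible with direct sums. Let $\varepsilon$ be a word of
length $a-1<m$. Take a real function $\vartheta\in C^\infty(\R)$ equal to $0$ for $t\ge\delta$ and to $\pi/2$
for $t\le-\delta$. Then
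$$U=\begin{pmatrix}\cos\vartheta(v_a)&-\sin\vartheta(v_a)\\
\sin\vartheta(v_a)&\cos\vartheta(v_a)\end{pmatrix}\quad\mbox{satisfies}\quad
U(\Gamma_a^0\oplus0)U^*=\Gamma_a^+\oplus\Gamma_a^-,$$
and it commutes with $T_\varepsilon\oplus T_\varepsilon$ modulo $\cJ_1$. Therefore
\begin{equation}\label{eq:6.3}
T_\varepsilon\oplus T_{\varepsilon0}\sim T_{\varepsilon+}\oplus T_{\varepsilon-}.
\end{equation}
We construct, by descending induction on the length of $\varepsilon$, direct sums $\Sigma^\pm_\varepsilon$ of
operators indexed by complete words such that $T_\varepsilon\oplus\Sigma_\varepsilon^-\sim\Sigma_\varepsilon^+$.
For a complete word we take $\Sigma^+_\varepsilon=T_\varepsilon$ and let $\Sigma^-_\varepsilon$ be the empty sum.
For the inductive step, add $\Sigma^-_{\varepsilon0}\oplus\Sigma^-_{\varepsilon+}\oplus\Sigma^-_{\varepsilon-}$
to both sides of (\ref{eq:6.3}). This shows that we may take
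$$\Sigma^\pm_\varepsilon=\Sigma^\pm_{\varepsilon+}\oplus\Sigma^\pm_{\varepsilon-}\oplus
\Sigma^\mp_{\varepsilon0}.$$
The empty word gives (\ref{eq:6.2}), and the recursion gives the count of occurrences.
\eproof

By Lemma \ref{lem:blocks} there is $\kappa\in\cJ_1$, $\kappa\ge0$, such that (\ref{eq:3.5}) holds for every
entry of the matrix $K$. Adding $\sum_{a=0}^mK_a^*K_a\in\cJ_1$ to it, we also arrange that
$\kappa\ge K_a^*K_a$ for $0\le a\le m$. This $\kappa$ does not depend on $E$. For a complete word we set
$$D_\varepsilon=S-i(\Gamma_\varepsilon+\kappa).$$
We say that $\omega\in\{\pm1\}^m$ is admissible for $\varepsilon$ if $\omega_a=-\varepsilon_a$ whenever
$\varepsilon_a\ne0$.

\begin{lemma}\label{lem:mourre}
If $\omega$ is admissible for $\varepsilon$, then $(1-s)D_\varepsilon-is$ is $\omega$-directed, uniformly in
$0\le s\le1$ and $1\le E\le4$.
\end{lemma}

{\it Proof.} For $|t|\le C_0$ we have $-t+2C_0\theta(t)^2\ge t^2/C_0-4\delta$. We apply this to $-\omega_av_a$
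and sum over $a$ to get
$$\sum_a\omega_av_a+2C_0\Gamma_\varepsilon\ge C_0^{-1}\Big(\sum_av_a^2-\frac14\Big).$$
For $t\ge0$ we also have $t\chi(t)^4\ge1-|\varphi(t)-E|$ and $|\varphi'(t)-1|\lesssim|\varphi(t)-E|$. Since
$|\tau-\omega\cdot X|\le1$, the quadratic forms of $i[S,\tau]$ and $\sum_a\omega_a\partial_aS$ differ by at
most $2\|Su\|\|u\|$. Combining these facts with (\ref{eq:6.1}), we find
$$\frac3{2C_0}\|u\|^2\le\langle i[S,\tau]u,u\rangle+C\langle\Gamma_\varepsilon u,u\rangle
+C\|u\|\Big(\|Su\|+\sum_{a=0}^m\|K_au\|\Big).$$
Let $0\le\eta\le1$, $\Gamma=\Gamma_\varepsilon+\kappa+\eta$ and $D=S-i\Gamma$. Each of
$\langle\Gamma_\varepsilon u,u\rangle$, $\|K_au\|^2$ and $\|\Gamma u\|^2$ is at most a constant times
$$\langle\Gamma u,u\rangle=-\im\langle Du,u\rangle\le\|Du\|\|u\|,$$
and $\|Su\|\le\|Du\|+\|\Gamma u\|$. Young's inequality now gives (\ref{eq:5.1}) for $D=D_\varepsilon-i\eta$.
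This settles the case $s\le1/2$. For $s\ge1/2$ the inequality (\ref{eq:5.1}) holds because
$\|((1-s)D_\varepsilon-is)u\|\ge\|u\|/2$ and $\|[S,\tau]\|\lesssim1$.
\eproof

Let $\log$ be the branch of the logarithm with argument in $(-3\pi/2,\pi/2)$. Suppose that $D$ is invertible,
$\im D\le0$, and $D-\zeta$ is of trace class for some number $\zeta$. Then $\log D$ is defined by the
holomorphic functional calculus, $\log D-\log\zeta$ is of trace class, and we put
$$\Theta(D)=-\im\tr(\log D-\log\zeta).$$
This quantity is unitarily invariant and additive under direct sums. If $E$ is not an eigenvalue of $P$, then
$\Theta(S)=\pi N(\sqrt E)$. The operators $D_\varepsilon$ are invertible for all $E\in[1,4]$, so
$$\Phi(E)=\sum_{\varepsilon\ {\rm complete}}{\rm sgn}\,\varepsilon\ \Theta(D_\varepsilon)$$
is a smooth function of $E$.

\begin{prop}\label{prop:count}
If $E\in[1,4]$ is not an eigenvalue of $P$, then $|\pi N(\sqrt E)-\Phi(E)|\lesssim b$.
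\end{prop}

{\it Proof.} Let $0<\eta\le1$, and let $\kappa$ act diagonally on direct sums. Put
$$D(0)=T^+-E-i\kappa-i\eta,\qquad K'=K+i\kappa,\qquad D(t)=D(0)+tK'.$$
We first show that
\begin{equation}\label{eq:6.4}
|\Theta(D(1))-\Theta(D(0))|\lesssim b.
\end{equation}
By (\ref{eq:6.2}), $\im D(1)\le-\eta$. Hence $\im D(t)\le-\eta$ for $0\le t\le1$, and $D(t)$ is invertible. By
the choice of $\kappa$ we can write $K'=\kappa^{1/2}Z\kappa^{1/2}$ with $\|Z\|\lesssim1$. Set
$Y=\kappa^{1/2}D(0)^{-1}\kappa^{1/2}$. The matrix $D(0)^{-1}$ is diagonal. By Lemma \ref{lem:mourre} and
Proposition \ref{prop:dir}, each of its entries lies in one of the classes $\cA_\omega$. So (\ref{eq:5.2})
gives
$$|\tr Y|=|\tr(\kappa D(0)^{-1})|\lesssim b,\qquad|\tr(ZY)|=|\tr(K'D(0)^{-1})|\lesssim b.$$
For $u=D(0)^{-1}\kappa^{1/2}y$ we have
$$\|Yy\|^2=\langle\kappa u,u\rangle\le-\im\langle D(0)u,u\rangle=\im\langle Yy,y\rangle.$$
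Summing over an orthonormal basis, we get $\|Y\|_2^2\lesssim b$. Let $\mu_j$ be the eigenvalues of $ZY$. By
Lidskii's theorem and Weyl's inequality,
$$\Big|\sum_j\mu_j\Big|+\sum_j|\mu_j|^2\lesssim b.$$
The determinant $\det(1+tK'D(0)^{-1})=\prod_j(1+t\mu_j)$ does not vanish on $[0,1]$, and its logarithmic
derivative is $\tr(D(t)^{-1}K')$. Therefore
$$\Theta(D(1))-\Theta(D(0))=-\im\int_0^1\tr(D(t)^{-1}K')\,dt=-\sum_j{\rm Arg}(1+\mu_j),$$
with ${\rm Arg}$ taking values in $(-\pi,\pi)$. Since $|{\rm Arg}(1+\mu)-\im\mu|\lesssim|\mu|^2$, we obtain
(\ref{eq:6.4}).

The same argument, with $T^-$ in place of $T^+$ and with $K'=i\kappa$, shows that
$\Theta(T^--E-i\eta)=\Theta(T^--E-i\kappa-i\eta)+\cO(b)$. Together with (\ref{eq:6.2}) and (\ref{eq:6.4}),
this yields
$$\Theta(S-i\eta)=\sum_{\varepsilon\ {\rm complete}}{\rm sgn}\,\varepsilon\ \Theta(D_\varepsilon-i\eta)+\cO(b),$$
uniformly in $\eta$. As $S$ and all the $D_\varepsilon$ are invertible, we may let $\eta\to0$.
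\eproof

\section{Proof of Theorem \ref{th:2}}

It remains to show that $\Phi$ is almost homogeneous.

\begin{prop}\label{prop:ode}
For $1\le E\le4$ we have $|2E\Phi'(E)-n\Phi(E)|\lesssim b$.
\end{prop}

We first deduce the theorem. By Proposition \ref{prop:ode}, the derivative of $E^{-n/2}\Phi(E)$ is $\cO(b)$.
Hence, by Proposition \ref{prop:count}, $|2^{-n}N(2)-N(1)|\lesssim b$, provided that $1$ and $4$ are not
eigenvalues. We apply this to the immersion $\lambda X$ and the metric it induces. The counting function
becomes $N(\lambda\,\cdot)$, and $b$ becomes $\lambda^{n-1}\int|A|+\lambda^{n-p}\int|A|^p$. Thus
$$\left|\frac{N(2\lambda)}{(2\lambda)^n}-\frac{N(\lambda)}{\lambda^n}\right|\lesssim
\lambda^{-1}\int_M|A|+\lambda^{-p}\int_M|A|^p$$
for all $\lambda>0$ outside a countable set. We replace $\lambda$ by $2^j\lambda$, sum over $j\ge0$ and use
(\ref{eq:1.1}). This proves (\ref{eq:1.3}) outside a countable set, and hence everywhere, because $N$ is
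continuous from the right.
\eproof

{\it Proof of Proposition \ref{prop:ode}.} Choose real functions $\psi_0,\psi,\psi_1\in C_0^\infty(\R)$ such
that $\psi_0=1$ on $[0,8]$, $\psi=1$ near ${\rm supp}\,\psi_0$, and $\psi_1=1$ on ${\rm supp}\,\psi$. We use
the same letters for the corresponding functions of $P$. Let $Q_a=\psi\pi_a\psi\in\cA$. As in Section 6,
Proposition \ref{prop:calc} and Lemma \ref{lem:fc} show that $Q_a$ commutes modulo $\cJ_1$ with $\varphi(P)$
and with the smooth functions of each $v_c$.

Fix a complete word $\varepsilon$ and an admissible $\omega$. Write $D=D_\varepsilon$, $D_s=(1-s)D-is$,
$z_s=(1-s)z-is$ and $\ell=\log D-\log z$. We know that $D_s^{-1}\in\cA_\omega$ uniformly in $s$. From the
formula $\log D=\log(-i)+\int_0^1(D+i)D_s^{-1}ds$ one obtains
\begin{gather}
\ell=(D-z)Y=Y(D-z),\qquad Y=-i\int_0^1z_s^{-1}D_s^{-1}ds\in\cA_\omega,\label{eq:7.1}\\
\partial_a\ell=-i\int_0^1D_s^{-1}(\partial_aD)D_s^{-1}ds,\qquad D^{-1}=-i\int_0^1D_s^{-2}ds.\label{eq:7.2}
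\end{gather}
The operator $Q_a\ell$ is of trace class and $X_a$ is bounded, so $\tr\partial_a(Q_a\ell)=0$. Thus
\begin{equation}\label{eq:7.3}
\sum_a\tr((\partial_aQ_a)\ell)+\sum_a\tr(Q_a\partial_a\ell)=0.
\end{equation}
We evaluate the two sums modulo $\cO(b)$.

We have $(1-\psi_0)(D-z)=-i(1-\psi_0)\kappa\in\cJ_1$, and likewise $(D-z)(1-\psi_0)\in\cJ_1$. By
(\ref{eq:7.1}) and (\ref{eq:5.2}), it follows that $\tr(B\ell)=\tr(\psi_0B\psi_0\ell)+\cO(b)$ for every
$B\in\cA$. For $B=\sum_a\partial_aQ_a-n$, the relation (\ref{eq:4.5}) gives $\psi_0B\psi_0\in\cJ_1$. Since
$\ell\in\cA_\omega$, we get
\begin{equation}\label{eq:7.4}
\sum_a\tr((\partial_aQ_a)\ell)=n\tr\ell+\cO(b).
\end{equation}

In the second sum we use that $[Q_a,D_s^{-1}]=D_s^{-1}[D_s,Q_a]D_s^{-1}$, where $[D_s,Q_a]\in\cJ_1$. By
(\ref{eq:7.2}) and (\ref{eq:5.2}), and since $\partial_a\kappa\in\cJ_1$,
\begin{equation}\label{eq:7.5}
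\tr(Q_a\partial_a\ell)=\tr\left(Q_a(\partial_aS-i\partial_a\Gamma_\varepsilon)D^{-1}\right)+\cO(b).
\end{equation}
By (\ref{eq:4.3}) and (\ref{eq:4.4}), the operator $\widetilde K=\sum_aQ_a\partial_aS-2P\varphi'(P)$ lies in
$\cK\cap\cA$. It satisfies $\widetilde K=\psi_1\widetilde K$, and $[D,\psi_1]=-i[\kappa,\psi_1]\in\cJ_1$.
Therefore
\begin{equation}\label{eq:7.6}
\tr(\widetilde KD^{-1})=\tr(\psi_1\widetilde K\psi_1D^{-1})+\tr(\widetilde K[D^{-1},\psi_1])=\cO(b).
\end{equation}
Next write $2t\varphi'(t)=2E+f_E(t)(\varphi(t)-E)$. The function $f_E$ is real and smooth, uniformly in $E$.
It equals $2$ for $t\le5$ and $-2E/z$ for $t\ge7$. Since $SD^{-1}=1+i(\Gamma_\varepsilon+\kappa)D^{-1}$, we
have
\begin{equation}\label{eq:7.7}
2P\varphi'(P)D^{-1}=2E(D^{-1}-z^{-1})+\left(f_E(P)+2E/z\right)+if_E(P)(\Gamma_\varepsilon+\kappa)D^{-1}.
\end{equation}
The middle term is self-adjoint and of finite rank, so its trace is real. The trace of the term containing
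$\kappa$ is $\cO(b)$. Moreover,
$$\im\tr\ell=-\Theta(D),\qquad\im\tr(D^{-1}-z^{-1})=\frac d{dE}\Theta(D).$$
Taking the imaginary part of (\ref{eq:7.3}) and using (\ref{eq:7.4})--(\ref{eq:7.7}), we arrive at
\begin{equation}\label{eq:7.8}
\Big(2E\frac d{dE}-n\Big)\Theta(D_\varepsilon)
=\re\sum_a\tr\left(\Psi(\Gamma_a^{\varepsilon_a})D_\varepsilon^{-1}\right)+\cO(b),
\end{equation}
where $\Psi(\Gamma)=\sum_cQ_c\partial_c\Gamma-f_E(P)\Gam��ma$ is linear in $\Gamma$ and does not depend on
$\varepsilon$.

We multiply (\ref{eq:7.8}) by ${\rm sgn}\,\varepsilon$, sum over the complete words, and show that the traces
cancel up to $\cO(b)$. The operator $\Psi(\Gamma_a^+)$ occurs for the words whose $a$-th letter is $+$ or $0$.
We pair each word $\varepsilon$ having $\varepsilon_a=+$ with the word $\varepsilon'$ obtained by changing this
letter to $0$. Their signs are opposite, so up to a sign the pair contributes the real part of
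\begin{equation}\label{eq:7.9}
\tr\left(\Psi(\Gamma_a^+)(D_\varepsilon^{-1}-D_{\varepsilon'}^{-1})\right)
=-i\tr\left(\Psi(\Gamma_a^+)D_\varepsilon^{-1}\Gamma_a^-D_{\varepsilon'}^{-1}\right).
\end{equation}
Any $\omega$ admissible for $\varepsilon$ is also admissible for $\varepsilon'$. Hence both inverses lie in
the same algebra $\cA_\omega$. Since $\Gamma_a^+=\theta(v_a)^2$ and $[Q_c,\theta(v_a)]\in\cJ_1$, we can write
$$\Psi(\Gamma_a^+)=B_1\theta(v_a)+\theta(v_a)B_2\pmod{\cJ_1},\qquad B_1,B_2\in\cA.$$
In the first term we commute $\theta(v_a)$ to the right through $D_\varepsilon^{-1}$. In the second we use the
cyclicity of the trace and commute it to the left through $D_{\varepsilon'}^{-1}$. The commutators of
$\theta(v_a)$ with $D_\varepsilon$ and $D_{\varepsilon'}$ belong to $\cJ_1$, so by (\ref{eq:5.2}) the errors
are $\cO(b)$. The remaining terms vanish, because $\theta(v_a)\Gamma_a^-=\Gamma_a^-\theta(v_a)=0$. Thus
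(\ref{eq:7.9}) is $\cO(b)$. The terms containing $\Psi(\Gamma_a^-)$ are treated in the same way, and the
proposition follows.
\eproof

\end{document}
```

Typographical correction: the definition following (7.8) should read `$\Psi(\Gamma)=\sum_cQ_c\partial_c\Gamma-f_E(P)\Gamma$`.
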